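# Which simply connected manifolds have the same Disc-presheaf?

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Disc-presheaf of a smooth manifold determines its factorisation homology and its embedding calculus. We classify closed simply connected manifolds of dimension $d\ge5$ up to equivalence of Disc-presheaves. For $d\not\equiv3\pmod4$ the presheaf is a complete diffeomorphism invariant; in particular, it detects exotic Kervaire spheres. For $d\equiv3\pmod4$ it forgets exactly connected sum with homotopy spheres that bound parallelisable manifolds.

## 1. Introduction

Manifolds are smooth, and we work with $\infty$-categories. Let $\mathrm{Disc}_d$ be the category of finite disjoint unions of copies of $\mathbb R^d$ and embeddings. Let $\mathrm{Disc}_d^{\le k}$ be the full subcategory on at most $k$ copies. A $d$-manifold $M$ defines a presheaf $E_M=\mathrm{Emb}(-,M)$ on $\mathrm{Disc}_d$. We write $E_M^{\le k}$ for its restriction to $\mathrm{Disc}_d^{\le k}$, and put $E_M^{\le\infty}=E_M$.

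The values of $E_M$ are the framed configuration spaces of $M$. The stages of the embedding calculus tower are $T_k\mathrm{Emb}(M,N)=\mathrm{Map}(E_M^{\le k},E_N^{\le k})$. An equivalence $E_M^{\le k}\simeq E_N^{\le k}$ has an underlying homotopy equivalence $f\colon M\to N$, with an isomorphism $TM\cong f^*TN$. We call it *oriented* if this isomorphism preserves given orientations.

### Previous results

Knudsen and Kupers [KnK] showed that $E_M$ does not see exotic smooth structures on closed simply connected 4-manifolds, but does detect some exotic spheres in higher dimensions. Mezher [M] proved that $\pi_0\mathrm{Aut}(E_M^{\le k})$ is residually finite when $M$ is closed and 2-connected of dimension at least 5 and $k<\infty$.

The strongest results so far are those of Krannich, Kupers and Mezher [KKM]. For $d\not\equiv1\pmod 4$ and $2\le k<\infty$, they prove that two oriented homotopy $d$-spheres have oriented equivalent $k$-truncated presheaves exactly when they differ by an element of $bP_{d+1}$. They also show that equivalences of 2-truncated presheaves preserve the Pontryagin–Thom collapse map. They leave two questions open.

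* **[KKM, Question 1.1]** Do truncated presheaves detect the Kervaire sphere?
* **[KKM, Question 1.2]** For which $\Sigma\in bP_{d+1}$ is $E_\Sigma\simeq E_{S^d}$, without truncation?

They note that for $d\ge5$ no two non-diffeomorphic closed manifolds were known to have equivalent presheaves.

### New results

**Theorem A.** *Let $M$ and $N$ be closed simply connected manifolds of dimension $d\ge5$, and let $3\le k\le\infty$.*

1. *If $d\not\equiv3\pmod4$, then $E_M^{\le k}\simeq E_N^{\le k}$ if and only if $M$ and $N$ are diffeomorphic.*
2. *If $d\equiv3\pmod4$, then $E_M^{\le k}\simeq E_N^{\le k}$ if and only if $M$ is diffeomorphic to $N\#\Sigma$ for some $\Sigma\in bP_{d+1}$.*

*The same holds for oriented equivalences and orientation-preserving diffeomorphisms.*

The even-dimensional case, the "only if" part of (2), and the "if" part of (2) for finite $k$ already follow from [KKM] and surgery. The new content consists of the next two theorems.

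**Theorem B.** *Let $d\equiv3\pmod4$ with $d\ge7$, let $M$ be any connected oriented $d$-manifold, and let $\Sigma\in bP_{d+1}$. There is an oriented equivalence of untruncated presheaves $E_{M\#\Sigma}\simeq E_M$.*

**Theorem C.** *Let $M,N$ be closed and simply connected of dimension $d\equiv1\pmod4$, with $d\ge5$. The homotopy equivalence underlying any equivalence $E_M^{\le3}\simeq E_N^{\le3}$ is homotopic to a diffeomorphism.*

These answer Question 1.2 completely, and Question 1.1 for every $k\ge3$. We do not decide Question 1.1 for $k=2$.

Factorisation homology is a colimit over $\mathrm{Disc}_d/M$, so it depends only on $E_M$. Hence all 28 oriented homotopy 7-spheres have the same factorisation homology, naturally in the coefficient algebra. By convergence of embedding calculus, Theorem B also gives $\mathrm{Emb}(\Sigma,Q)\simeq\mathrm{Emb}(S^d,Q)$ whenever $\dim Q\ge d+3$.

### Method

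The key idea of [M] is that Sullivan's profinite Hasse principle [S] applies to truncated presheaves. Their automorphism groups therefore kill the finite residuals that arise from Deligne's extension of $\mathrm{Sp}_{2g}(\mathbb Z)$ as in [KRW]. Mezher points out that a $\lim^1$ term obstructs passing to $k=\infty$. We show that this term vanishes by applying his idea a second time, to a tangential structure that trivialises a multiple of a Hirzebruch class.

For Theorem C we show that the 3-truncated presheaf remembers a fundamental class of the symmetric square of $M$. This class provides a nullbordism of the projectivised tangent bundle over a normal bordism from $M$ to $N$. The fibre $\mathbb{RP}^{d-1}$ has odd Euler characteristic, which forces the Arf invariant of the bordism to vanish.

## 2. A residual finiteness criterion

Write $\mathrm{fr}(\Gamma)$ for the intersection of the finite index subgroups of a group $\Gamma$. Thus $\Gamma$ is residually finite when $\mathrm{fr}(\Gamma)=1$. Residual finiteness passes to subgroups, inverse limits, and quotients by finite normal subgroups. A residually finite group has no nontrivial divisible subgroup.

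Call a presheaf on a small category *finite* if it is built by attaching finitely many cells $D^j\times y(c)$, with $y(c)$ representable. Finite presheaves are closed under finite colimits. We need the following form of the Sullivan–Mezher argument, in which the values need not be finite complexes.

**Proposition 2.1.** *Let $X$ be a finite presheaf whose values are simply connected with finitely generated homotopy groups. Then $\pi_0\mathrm{Aut}(X)$ is residually finite and $\pi_1\mathrm{Aut}(X)$ is finitely generated.*

*Proof.* For a simply connected space $Y$ with finitely generated homotopy groups, put
$$Y_s=\prod_{p\le s}\tau_{\le s}(\mathbb F_p)_sY,$$
where $(\mathbb F_p)_s$ is the $s$-th stage of the Bousfield–Kan tower. This is a functorial tower under $Y$ of simply connected $\pi$-finite spaces, and $\lim_s\pi_iY_s$ is the profinite completion of $\pi_iY$ [BK]. Applying it objectwise gives maps $\eta_s\colon X\to X_s$.

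For a finite presheaf $A$, put $Q=\mathrm{Map}(A,X)$ and $Q_s=\mathrm{Map}(A,X_s)$. Each $Q_s$ is $\pi$-finite. We claim:

* (a) At every basepoint and for all $i\ge1$, the group $\pi_iQ$ is polycyclic, and its profinite completion maps isomorphically to $\lim_s\pi_iQ_s$.
* (b) The map $\pi_0Q\to\lim_s\pi_0Q_s$ is injective.

Both claims hold for $A=\varnothing$. Suppose they hold for $A'$, with mapping spaces $Q'$ and $Q'_s$. Let $A=A'\cup(D^j\times y(c))$ and $Y=X(c)$.

The fibration $Q\to Q'$ is pulled back from $\mathrm{Map}(D^j,Y)\to\mathrm{Map}(S^{j-1},Y)$. Its fibre $F$ through a point $u$ is $\Omega^jY$. Since $Y$ is simply connected, $\pi_1Q'$ acts on $\pi_0F=\pi_jY$ by translations, through a homomorphism $\partial$. We get an exact sequence of groups
$$\cdots\to\pi_2Q'\to\pi_1F\to\pi_1Q\to\pi_1Q'\xrightarrow{\partial}\pi_jY,$$
and likewise for each $s$. Profinite completion is exact on polycyclic groups, and inverse limits are exact on towers of finite groups. So the five lemma gives (a).

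Suppose $u,v\in Q$ have the same image in each $\pi_0Q_s$. By induction we may assume they lie in the same fibre, where they differ by some $\delta\in\pi_jY$. For each $s$, the image of $\delta$ lies in $\partial(\pi_1Q'_s)$. By compactness and (a) for $Q'$, the element $\delta$ lies in the profinite closure of $\partial(\pi_1Q')$. Subgroups of finitely generated abelian groups are closed, so $\delta\in\partial(\pi_1Q')$. This proves (b).

Now take $A=X$. The group $\pi_0\mathrm{Aut}(X)$ acts by precomposition on the finite sets $\pi_0Q_s$. By (b), every nontrivial element moves some $[\eta_s]$. This proves residual finiteness, and (a) gives finite generation. ∎

**Lemma 2.2.** *If $P$ is a closed manifold and $k<\infty$, then $E_P^{\le k}$ is finite.*

*Proof.* Suppose $U_1,\dots,U_r$ is an open cover of a manifold $U$ such that every set of at most $k$ points lies in some $U_i$. It induces open covers of the framed configuration spaces of at most $k$ points. So $E_U^{\le k}$ is a finite colimit of the presheaves of the intersections of the $U_i$.

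By compactness of $P^k$, the manifold $P$ has such a cover by finite disjoint unions of small geodesically convex balls. The intersections are finite disjoint unions of open discs. A union of at most $k$ discs is representable. A union of more than $k$ discs has such a cover, obtained by omitting one disc at a time. Induction on the number of discs finishes the proof. ∎

## 3. Proof of Theorem B

Write $d=2n+1$, with $n\ge3$ odd, and put $2n+2=4m$. Fix $g=5$ and let $P=\#^g(S^n\times S^n)$. Choose a disc $D=D^{2n}\subset P$ and put $P^\circ=P\setminus\mathrm{int}\,D$. Let $\Gamma=\pi_0\mathrm{Diff}^+(P)$.

For $1\le k\le\infty$, let $G_k$ be the group of oriented automorphisms of $E_P^{\le k}$. Let $H_k$ be the group of invertible elements in $T_k\mathrm{Emb}_\partial(D,D)$. Then $G_\infty=\lim G_k$, $H_\infty=\lim H_k$ and $H_1=\Omega^{2n}SO(2n)$. Extension by the identity gives compatible homomorphisms $H_k\to G_k$ [KK1, KK2].

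**Theorem 3.1.** *We have $\lim^1_k\pi_1G_k=0$, and $\pi_0G_\infty$ is residually finite.*

### 3.1. Quoted results

**(F1)** [Kr] The image $\Lambda$ of $\Gamma\to\mathrm{Sp}_{2g}(\mathbb Z)$ has finite index and contains $-1$. The finite group $\Theta_{2n+1}=\pi_0\mathrm{Diff}_\partial(D)$ embeds in $\Gamma$ as a normal subgroup. The quotient is an extension of $\Lambda$ by the module $A=\mathrm{Hom}(H_n(P),S\pi_nSO(n))$. Here $S\pi_nSO(n)$ is the image of $\pi_nSO(n)$ in $\pi_nSO(n+1)$.

**(F2)** [De] Let $c\in H^2(\mathrm{Sp}_{2g}(\mathbb Z);\mathbb Z)$ classify the central extension induced by the universal cover of $\mathrm{Sp}_{2g}(\mathbb R)$. Every finite index subgroup of this extension contains the central subgroup $2\mathbb Z$.

**(F3)** [KKM, Theorem 2.3] We have $\mathrm{fr}(\Gamma)=bP_{2n+2}$.

**(F4)** The manifold $P^\circ$ has handle dimension $n\le2n-3$. So the connectivity of $\mathrm{Emb}(P^\circ,P)\to T_k\mathrm{Emb}(P^\circ,P)$ tends to infinity with $k$ [GW, GK]. Moreover, there is a fibre sequence
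$$T_\infty\mathrm{Emb}_\partial(D,D)\to T_\infty\mathrm{Emb}(P,P)\to\mathrm{Emb}(P^\circ,P),$$
compatible with ordinary isotopy extension [KnK, Theorem 6.1].

**(F5)** [DT; see also BW2] Let $\mathcal O$ be the little $2n$-discs operad, and let $\mathrm{Map}_{\le k}$ denote derived maps of $k$-truncated operads. The tower of fibres of $T_k\mathrm{Emb}_\partial(D,D)\to H_1$ is equivalent to the tower $\Omega^{2n+1}\mathrm{Map}_{\le k}(\mathcal O,\mathcal O)$, with loops based at the identity.

**(F6)** [KK1, §7] For finite $k$, the identity component of $\mathrm{Map}_{\le k}(\mathcal O,\mathcal O)$ is nilpotent with finitely generated homotopy groups. Its map to the corresponding component of $\mathrm{Map}_{\le k}(\mathcal O,\mathcal O_{\mathbb Q})$ is a rationalisation.

**(F7)** [FTW, Corollaries 5 and 6] At the canonical basepoint, $\pi_i\mathrm{Map}(\mathcal O,\mathcal O_{\mathbb Q})$ is the $i$-th homology of Kontsevich's graph complex. It vanishes for $i=2n+1$ and $i=2n+2$. Indeed, one-loop classes have degree less than $2n$, and the other classes have degree at least $4n-3>2n+2$.

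### 3.2. A central extension

The group $G_1$ consists of the orientation-preserving bundle maps $TP\to TP$ covering homotopy equivalences. These equivalences have degree one, since $\chi(P)\ne0$. So $BG_1$ carries an oriented fibration with fibre $P$, with a vector bundle $T$ on its total space.

Choose $\lambda\in H^{4m}(BSO(2n);\mathbb Z)$ whose rationalisation is a nonzero multiple of the Hirzebruch class $L_m$. Fibre integration gives
$$\kappa=\int_P\lambda(T)\in H^2(BG_1;\mathbb Z).$$

The total space of a smooth $P$-bundle over a closed oriented surface $S$ has signature $\pm4\langle c,[S]\rangle$ [Me]. By the signature theorem, the pullback of $\kappa$ to $B\mathrm{Diff}^+(P)$ is therefore rationally a nonzero multiple of $c$. The group $\Gamma$ is finitely generated by (F1). So after replacing $\lambda$ by a nonzero multiple, we may assume that this pullback equals $bc$ integrally, for some integer $b>0$.

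For a group $J$ mapping to $G_1$, define
$$\widetilde J=\Omega\,\mathrm{fib}\big(BJ\xrightarrow{\kappa}K(\mathbb Z,2)\big).$$
There is a natural exact sequence
$$0\to\pi_1\widetilde J\to\pi_1J\xrightarrow{\kappa}\mathbb Z\to\pi_0\widetilde J\to\pi_0J\to1.\tag{1}$$
Let $z\in\pi_0\widetilde J$ be the image of $1\in\mathbb Z$. For $J=\mathrm{Diff}^+(P)$, the group $\widetilde\Gamma=\pi_0\widetilde J$ is the central extension of $\Gamma$ by $\mathbb Z$ with class $bc$.

**Lemma 3.2.** *There is an integer $r_0>0$ with $z^{r_0}\in\mathrm{fr}(\widetilde\Gamma)$.*

*Proof.* Lift $-1\in\Lambda$ to an element $\iota\in\Gamma/\Theta_{2n+1}$. This group acts on the coset $A\iota$ by conjugation, and $a\in A$ acts as translation by $2a$. So $A$ has finitely many orbits on the coset, and the centraliser of $\iota$ maps onto a finite index subgroup of $\Lambda$. The centraliser meets $A$ in the finite group $A[2]$.

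Let $\Gamma'\le\Gamma$ be the preimage of this centraliser. Then $\Gamma'\to\mathrm{Sp}_{2g}(\mathbb Z)$ has image of finite index, and kernel of some finite order $t$.

Let $q$ be a homomorphism from $\widetilde\Gamma$ to a finite group, and let $r$ be the order of $q(z)$. Let $\Gamma''$ be the intersection of $\Gamma'$ with the image of $\ker q$. Its image $\Lambda''\le\mathrm{Sp}_{2g}(\mathbb Z)$ has finite index.

The subgroup $\ker q/\langle z^r\rangle$ splits the extension $\widetilde\Gamma/\langle z^r\rangle$ over $\Gamma''$. Hence $\frac br\,c=0$ in $H^2(\Gamma'';\mathbb Q/\mathbb Z)$. By the five-term exact sequence, the kernel of inflation from $\Lambda''$ is killed by $t$. So $\frac{tb}r\,c=0$ in $H^2(\Lambda'';\mathbb Q/\mathbb Z)$.

This says that the preimage of $\Lambda''$ in Deligne's extension has a homomorphism to $\mathbb Q/\mathbb Z$ sending $1\in\mathbb Z$ to $tb/r$. Its image is finitely generated, hence finite. By (F2), $r$ divides $2tb$. Take $r_0=2tb$. ∎

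### 3.3. The finite stages

**Lemma 3.3.** *For finite $k$, the groups $\pi_0G_k$ and $\pi_0\widetilde G_k$ are residually finite. The groups $\pi_1G_k$ and $\pi_1\widetilde G_k$ are finitely generated.*

*Proof.* Let $B$ be either $B\mathrm{Spin}(2n)$ or the fibre of $\lambda\colon B\mathrm{Spin}(2n)\to K(\mathbb Z,2n+2)$. Both spaces are 2-connected with finitely generated homotopy groups.

Let $\Theta_B$ be the presheaf on $\mathrm{Disc}_{2n}^{\le k}$ of lifts of the tangent bundle to $B$. It is the restriction of a homotopy sheaf, so $\mathrm{Map}(E_P^{\le k},\Theta_B)$ is the space of $B$-structures on $P$. Choose such a structure compatible with the orientation. It makes $E_P^{\le k}$ an object $X$ of the slice category over $\Theta_B$, which is the category of presheaves on $\mathrm{Disc}_{2n}^{\le k}/\Theta_B$.

The presheaf $X$ is finite by Lemma 2.2. Its value on $\ell$ discs is a fibre of
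$$\mathrm{Emb}(\sqcup_\ell\mathbb R^{2n},P)\to\Theta_B(\mathbb R^{2n})^\ell.$$
Taking homotopy orbits by $O(2n)^\ell$ identifies this with a fibre of $\mathrm{Conf}_\ell(P)\to B^\ell$. It is therefore simply connected with finitely generated homotopy groups, and Proposition 2.1 applies.

For $B=B\mathrm{Spin}(2n)$, the fibre of $B\mathrm{Aut}(X)\to BG_k$ is the space of spin structures on $P$, which is a $K(\mathbb Z/2,1)$.

For the second choice of $B$, integrating the trivialisation of $\lambda(T)$ gives a map $B\mathrm{Aut}(X)\to B\widetilde G_k$. The trivialisations of $\lambda(TP)$ form a torsor for $\mathrm{Map}(P,K(\mathbb Z,2n+1))$. Integration exhibits $K(\mathbb Z,1)$ as the 1-truncation of this mapping space. So the fibre of $B\mathrm{Aut}(X)\to B\widetilde G_k$ is again connected with finite fundamental group.

In both cases the claims follow from the long exact sequence of homotopy groups. ∎

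### 3.4. The disc

**Lemma 3.4.** *The group $\pi_0\widetilde H_\infty$ is residually finite.*

*Proof.* Call a tower *essentially finite* if, for each $k$, some later stage has finite image in the $k$-th stage.

Let $i\in\{2n+1,2n+2\}$. By (F6), the higher homotopy groups of $\mathrm{Map}_{\le k}(\mathcal O,\mathcal O_{\mathbb Q})$ are finite-dimensional vector spaces. Their towers are therefore Mittag-Leffler. In degree $i$ the limit is zero by (F7), so the tower is pro-zero. By (F6) again, the tower $\pi_i\mathrm{Map}_{\le k}(\mathcal O,\mathcal O)$ is essentially finite.

Let $F_k$ be the fibre of $H_k\to H_1$. It is a union of components of the fibre in (F5). Hence the towers $\pi_0F_k$ and $\pi_1F_k$ are essentially finite.

The group $\pi_0H_1=\pi_{2n}SO(2n)$ is finite. The group $\pi_1H_1=\pi_{4m}BSO(2n)$ has rank one, and on it $\kappa$ is evaluation of $\lambda$, up to sign. This map is nonzero, because the coefficient of $p_m$ in $L_m$ is nonzero. By (1), both $\pi_0\widetilde H_1$ and $\pi_1\widetilde H_1$ are finite.

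Now use the fibre sequences $F_k\to\widetilde H_k\to\widetilde H_1$. For $j=0,1$, the image of $\pi_jF_k$ has finite index in $\pi_j\widetilde H_k$. So the towers $\pi_j\widetilde H_k$ are essentially finite. For $j=1$ this makes $\lim^1$ vanish, so $\pi_0\widetilde H_\infty=\lim\pi_0\widetilde H_k$. For $j=0$ it shows that this limit embeds in a product of finite groups. ∎

**Lemma 3.5.** *The subgroup of $\pi_0\widetilde G_\infty$ fixing the class of the inclusion in $\pi_0\mathrm{Emb}(P^\circ,P)$ is residually finite.*

*Proof.* We first show that (F4) restricts to a fibre sequence $H_\infty\to G_\infty\to\mathrm{Emb}(P^\circ,P)$. Let $e$ denote extension by the identity on components, and suppose $e(x)$ is invertible. Its inverse also fixes the inclusion, so it equals $e(y)$ for some $y$. Then $xy$ and $yx$ lie in $e^{-1}(1)$, which is the image of $\pi_1\mathrm{Emb}(P^\circ,P)$. By ordinary isotopy extension, this image consists of classes of diffeomorphisms. So $x$ is invertible, as required.

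Pulling back along $\widetilde G_\infty\to G_\infty$ gives a fibre sequence
$$\widetilde H_\infty\to\widetilde G_\infty\to\mathrm{Emb}(P^\circ,P).$$
The subgroup in the lemma is thus the quotient of $\pi_0\widetilde H_\infty$ by the image of $\pi_1\mathrm{Emb}(P^\circ,P)$. By Lemma 3.4, it suffices to show that this image is finite.

Put $J=\mathrm{Diff}_\partial(D)$. By comparison with the corresponding sequence for diffeomorphisms, the map from $\pi_1\mathrm{Emb}(P^\circ,P)$ factors through the kernel of $\pi_0\widetilde J\to\widetilde\Gamma$. The element $z$ generates a finite index subgroup of $\pi_0\widetilde J$ and has infinite order in $\widetilde\Gamma$. So this kernel is finite. ∎

### 3.5. Conclusion

*Proof of Theorem 3.1.* By the Milnor sequence, $L=\lim^1\pi_1\widetilde G_k$ is the kernel of $\pi_0\widetilde G_\infty\to\lim\pi_0\widetilde G_k$. It is divisible, because $\lim^1$ is right exact and the groups $\pi_1\widetilde G_k\otimes\mathbb Z/p$ are finite by Lemma 3.3.

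For large $k$ we have $\pi_0\mathrm{Emb}(P^\circ,P)=\pi_0T_k\mathrm{Emb}(P^\circ,P)$. So $L$ fixes the class of the inclusion. Lemma 3.5 now gives $L=0$.

Let $I_k\le\mathbb Z$ be the image of $\kappa\colon\pi_1G_k\to\mathbb Z$. By Lemmas 3.2 and 3.3, the map $\widetilde\Gamma\to\pi_0\widetilde G_k$ kills $z^{r_0}$. By (1), this means that
$$r_0\in I_k\quad\text{for every finite }k.$$
Hence the decreasing sequence $(I_k)$ stabilises, and $\lim^1I_k=0$.

The exact sequences $0\to\pi_1\widetilde G_k\to\pi_1G_k\to I_k\to0$ now give $\lim^1\pi_1G_k=0$. Thus $\pi_0G_\infty=\lim\pi_0G_k$, which is residually finite by Lemma 3.3. ∎

*Proof of Theorem B.* We finish as in [KKM]. Their Theorem 2.2, which is valid for $k=\infty$ and has an oriented version, states the following. If two diffeomorphisms $\partial M_0\to\partial M_1$ induce homotopic maps of presheaves, then the two manifolds obtained by gluing along them have equivalent presheaves.

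Embed $M_0=\natural^g(S^n\times D^{n+1})$ in a disc in $M$. Let $M_1$ be the closure of its complement, so that $M=M_0\cup_PM_1$. Let $\psi\in\Gamma$ be the image of $\Sigma\in\Theta_{2n+1}$. Regluing by $\psi$ gives $M\#\Sigma$.

By (F3), $\psi\in\mathrm{fr}(\Gamma)$. By Theorem 3.1, $\psi$ is therefore trivial in $\pi_0G_\infty$. The gluing theorem gives $E_{M\#\Sigma}\simeq E_M$. ∎

## 4. The fundamental class of the symmetric square

This section refines the naturality of the collapse map in [KKM, Theorem 2.6], which builds on work of Naef and Safronov. The extra ingredient is the multiplicativity of Atiyah duality; compare [C].

### 4.1. Extending functors

Let $\mathrm{Mfd}$ be the category of interiors of compact $d$-manifolds and embeddings. Let $\mathcal M$ be the category with the same objects and with morphism spaces $\mathrm{Map}(E_M^{\le3},E_N^{\le3})$. A functor from either category to a cocomplete category has *degree $\le3$* if it is left Kan extended from $\mathrm{Disc}_d^{\le3}$.

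**Lemma 4.1.** *A functor on $\mathcal M$ has degree $\le3$ if and only if its restriction to $\mathrm{Mfd}$ does. Restriction is an equivalence between the two categories of functors of degree $\le3$.*

*Proof.* By the Yoneda lemma, the slice $\mathrm{Disc}_d^{\le3}/M$ is the same in both categories. This proves the first claim. Both functor categories are then equivalent to the category of functors on $\mathrm{Disc}_d^{\le3}$. ∎

So any diagram of functors of degree $\le3$ on $\mathrm{Mfd}$ extends uniquely to $\mathcal M$.

Having degree $\le3$ is preserved by colimits of functors, and by composition with colimit-preserving functors. For $\ell\le3$, the functor $\mathrm{Emb}(\sqcup_\ell\mathbb R^d,M)$ has degree $\le3$. So does the power $\mathrm{Fr}(M)^\ell$ of the frame bundle. Indeed, by [BW1] it suffices to check descent for open covers $\{U_i\}$ in which any three points lie in one member, and then $\{\mathrm{Fr}(U_i)^\ell\}$ is an open cover of $\mathrm{Fr}(M)^\ell$. Taking $O(d)^{a+b}$-orbits, we see that
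$$M\mapsto(\Sigma^\infty_+M)^{\otimes a}\otimes(M^{-TM})^{\otimes b}\quad\text{has degree}\le3\text{ when }a+b\le3.\tag{2}$$

### 4.2. A bordism group

For a $d$-dimensional vector bundle $\tau$, let $\mathbb P(\tau)$ be its projectivisation, with vertical tangent bundle $T_v$. A *system* consists of:

* a space $Y$ with a $d$-dimensional vector bundle $\tau$;
* a space $Z$ with a $2d$-dimensional vector bundle $\zeta$;
* a map $j\colon\mathbb P(\tau)\to Z$ with an isomorphism $j^*\zeta\cong\tau\oplus T_v\oplus\mathbb R$.

Projectivisation preserves colimits of spaces over $BO(d)$. So systems form a cocomplete category, with colimits computed on $Y$ and $Z$ separately. Define a colimit-preserving functor from systems to spectra by
$$\mathcal N=\mathrm{fib}\big(Y^{-\tau}\to\mathbb P(\tau)^{-\tau-T_v}\xrightarrow{j}\Sigma Z^{-\zeta}\big).$$
The first map is the fibrewise Pontryagin–Thom collapse.

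By the Pontryagin–Thom theorem, $\pi_0\mathcal N$ is the bordism group of pairs $(V,U)$ of the following kind:

* $V$ is a closed $d$-manifold over $Y$, with a stable isomorphism $TV\cong\tau|_V$;
* $U$ is a compact $2d$-manifold over $Z$, with a stable isomorphism $TU\cong\zeta|_U$;
* $\partial U=\mathbb P(\tau|_V)$, compatibly with these structures.

For $M\in\mathrm{Mfd}$, let $C(M)$ be the spherical blow-up of $M\times M$ along the diagonal, divided by the flip. It is a $2d$-manifold with interior $\mathrm{Conf}_2(M)/C_2$ and boundary $\mathbb P(TM)$. Thus $M$ and $C(M)$, with their tangent bundles, form a system $\mathcal T(M)$.

The two spaces in $\mathcal T(M)$, with their bundles, are homotopy orbits of $\mathrm{Emb}(\mathbb R^d,M)$ and $\mathrm{Emb}(\sqcup_2\mathbb R^d,M)$. So $\mathcal T$ has degree $\le3$ and extends to $\mathcal M$. For closed $M$ we have a class
$$[M,C(M)]\in\pi_0\mathcal N\mathcal T(M).$$

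**Theorem 4.2.** *If $M,N$ are closed and $\varphi\colon E_M^{\le3}\to E_N^{\le3}$ is an equivalence, then $\varphi_*[M,C(M)]=[N,C(N)]$.*

### 4.3. Proof of Theorem 4.2

For a locally compact space $A$, let $K(A)$ be the Spanier–Whitehead dual of its one-point compactification. This is covariant for open embeddings and contravariant for proper maps. For compact $A$ it is the function spectrum $\mathbb S^A$, with unit $1\in\pi_0K(A)$. Atiyah duality gives a natural equivalence $K(M)\simeq M^{-TM}$.

Consider the symmetric square
$$SP^2M=(M\times M)/C_2=C(M)\cup_{\mathbb P(TM)}M.$$

**Lemma 4.3.** *There is an equivalence $K(SP^2M)\simeq\mathcal N\mathcal T(M)$, natural on $\mathrm{Mfd}$. For closed $M$ it sends $1$ to $[M,C(M)]$.*

*Proof.* A point of $\Omega^\infty K(SP^2M)$ is represented by a compactly supported map $h\colon SP^2M\times\mathbb R^r\to S^r$. First make $h$ transverse to $0$ on $M\times\mathbb R^r$. Its pullback to $\mathbb P(TM)\times\mathbb R^r$ is then transverse too, since $\mathbb P(TM)\to M$ is a submersion. Next make its pullback to $C(M)\times\mathbb R^r$ transverse, relative to the boundary. The two preimages of $0$ form a pair $(V,U)$ as in §4.2.

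The same construction applies to families over simplices and to all spaces of the spectrum. It commutes with extension by the basepoint along open embeddings. It therefore gives a natural map from the fibre sequence
$$K(\mathrm{int}\,C(M))\to K(SP^2M)\to K(M)$$
to the fibre sequence of bordism spectra
$$C(M)^{-TC(M)}\to\mathcal N\mathcal T(M)\to M^{-TM}.$$
The outer maps are the Atiyah duality equivalences, so the middle map is an equivalence.

For closed $M$, the unit is represented by the projection to $\mathbb R^r\subset S^r$. Its preimages of $0$ are $M$ and $C(M)$. ∎

In particular, $K(SP^2-)$ has degree $\le3$. By Lemma 4.1, the equivalence of Lemma 4.3 is natural on $\mathcal M$. It remains to show that $\varphi_*(1)=1$.

Call a spectrum $R$ with a map $(R\otimes R)_{hC_2}\to R$ a *magma*. For a magma $R$, put
$$\mathcal Q(R)=R\times_{R^{hC_2}}(R\otimes R)^{hC_2},$$
where $C_2$ acts trivially on $R$.

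Restriction to the diagonal, $K(M)\otimes K(M)\simeq K(M\times M)\to K(M)$, makes $K(M)$ a magma. The maps from $M$ and $M\times M$ to $SP^2M$ then give a natural map
$$\alpha_M\colon K(SP^2M)\to\mathcal Q(K(M)).$$

The magma structure and $\alpha$ are encoded by a $C_2$-equivariant commutative square with corners $K(SP^2M)$, $K(M)\otimes K(M)$, $K(M)$ and $K(M)$. All four have degree $\le3$, by (2) and Lemma 4.3. So both the magma structure and $\alpha$ are natural on $\mathcal M$.

For closed $M$, the map $\alpha_M$ is an equivalence. Indeed, the flip acts freely off the diagonal, so $SP^2M$ is the homotopy pushout of
$$M\leftarrow M\times BC_2\to(M\times M)_{hC_2}.$$

Next, restriction to a point $x\in M$ is a map of magmas $K(M)\to\mathbb S$. These restrictions define a point
$$\mathrm{ev}_M\in\mathcal H(M):=\mathrm{Map}\big(M,\mathrm{Map}_{\mathrm{magma}}(K(M),\mathbb S)\big),$$
and this point is natural for embeddings.

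The underlying space of $M$ and the magma $K(M)$ are functors on $\mathcal M$, so $\mathcal H$ is a functor $\mathcal M\to\mathrm{Spaces}^{\mathrm{op}}$. The space $\mathcal H(M)$ is naturally the equaliser of two maps
$$\mathrm{Map}(\Sigma^\infty_+M\otimes K(M),\mathbb S)\rightrightarrows\mathrm{Map}(\Sigma^\infty_+M\otimes K(M)^{\otimes2},\mathbb S)^{hC_2}.$$
By (2), $\mathcal H$ has degree $\le3$. This is the one step that needs three points. The constant functor at a point is initial among functors to $\mathrm{Spaces}^{\mathrm{op}}$, so it also has degree $\le3$. By Lemma 4.1, $\mathrm{ev}$ is natural on $\mathcal M$.

Regard $\mathrm{ev}_M$ as a map of magmas $K(M)\to\mathbb S^M$. Let $f$ be the homotopy equivalence underlying $\varphi$. Naturality gives a homotopy of maps of magmas
$$f^*\circ\mathrm{ev}_N\circ\varphi_*\simeq\mathrm{ev}_M.$$
Put $\beta_M=\mathcal Q(\mathrm{ev}_M)\circ\alpha_M$. It follows that
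$$\mathcal Q(f^*)\circ\beta_N\circ\varphi_*\simeq\beta_M.\tag{3}$$

For closed $M$, the map $\mathrm{ev}_M$ is the identification $K(M)=\mathbb S^M$, so $\beta_M$ is an equivalence. The construction of $\beta_M$ is also natural for the proper map $M\to\mathrm{pt}$. Hence $\beta_M(1)$ is the image of $\beta_{\mathrm{pt}}(1)\in\pi_0\mathcal Q(\mathbb S)$ under $\mathbb S\to\mathbb S^M$. The same holds for $N$, so $\mathcal Q(f^*)\beta_N(1)=\beta_M(1)$.

Since $\mathcal Q(f^*)\beta_N$ is an equivalence, (3) gives $\varphi_*(1)=1$. This proves Theorem 4.2. ∎

## 5. Proofs of Theorems C and A

Consider a degree one normal map of even-dimensional compact manifolds, not necessarily orientable, that is a homotopy equivalence on the boundary. It has a Kervaire–Arf invariant $\mathrm{Arf}\in\mathbb Z/2$, the image of its surgery obstruction in the quadratic $L$-group of $\mathbb F_2$. We use the following standard properties [B, RS, W].

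* **(S1)** The invariant depends only on the normal bordism class relative to the boundary. It vanishes for homotopy equivalences, and for the boundary of a degree one normal map of pairs.
* **(S2)** It is additive under gluing along parts of the boundary over which the maps are homotopy equivalences of pairs.
* **(S3)** For a closed even-dimensional manifold $Q$, we have $\mathrm{Arf}(h\times\mathrm{id}_Q)=\chi(Q)\,\mathrm{Arf}(h)$.
* **(S4)** For a simply connected target of dimension $4j+2\ge6$, it is the only obstruction to surgery to a homotopy equivalence. The Kervaire plumbing gives a normal map $K_0\to D^{4j+2}$ with invariant $1$.

Let $M,N$ be closed and simply connected of dimension $d\ge5$. Let $\varphi\colon E_M^{\le3}\to E_N^{\le3}$ be an equivalence, with underlying map $f$.

The induced equivalence of systems gives a homotopy equivalence of pairs
$$f_2\colon(C(M),\mathbb P(TM))\to(C(N),\mathbb P(TN)).$$
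On the boundary, $f_2$ is the projectivisation of the bundle map covering $f$. Theorem 4.2 provides a bordism from $(M,C(M))$ to $(N,C(N))$ over $\mathcal T(N)$. After choosing compatible functions to $I=[0,1]$, this bordism consists of two normal maps:

1. A normal bordism $h\colon W\to N\times I$ from $f$ to $\mathrm{id}_N$.
2. A normal map of pairs $(U,\partial U)\to(C(N)\times I,\partial)$ whose boundary is
$$f_2\ \cup\ \mathbb P(h)\ \cup\ \mathrm{id}_{C(N)}.$$

Here $\mathbb P(h)\colon\mathbb P(h^*TN)\to\mathbb P(TN)\times I$ is the pullback of $h$ to the projective bundle. All these maps have degree one, since they are the identity over $1\in I$.

*Proof of Theorem C.* Let $d\equiv1\pmod4$. By (S1), the boundary of the second normal map has Arf invariant zero. Its pieces $f_2$ and $\mathrm{id}_{C(N)}$ are homotopy equivalences of pairs. So (S2) gives
$$\mathrm{Arf}(\mathbb P(h))=0.\tag{4}$$

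Suppose that $\mathrm{Arf}(h)=1$. Form the boundary connected sum, at the end over $1\in I$,
$$h'\colon W\natural K_0\to(N\times I)\natural D^{d+1}\cong N\times I.$$
By (S2) and (S4), $h'$ is normally bordant, relative to the boundary, to a homotopy equivalence. Pulling this bordism back to the projective bundle shows that $\mathrm{Arf}(\mathbb P(h'))=0$.

On the other hand, the projective bundle is trivial over the added disc. So (S2), (S3) and (4) give
$$\mathrm{Arf}(\mathbb P(h'))=\mathrm{Arf}(\mathbb P(h))+\chi(\mathbb{RP}^{d-1})=1,$$
because $d-1$ is even. This is a contradiction.

Hence $\mathrm{Arf}(h)=0$. By (S4), we may replace $W$ by an $h$-cobordism. The $h$-cobordism theorem then shows that $f$ is homotopic to a diffeomorphism. ∎

*Proof of Theorem A.* The "if" statements are trivial or follow from Theorem B by truncation.

Conversely, an equivalence for some $k\ge3$ restricts to one for $k=3$. It therefore gives a normal bordism $h\colon W\to N\times I$ as above. There are three cases.

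* If $d$ is even, the surgery obstruction group $L_{d+1}(\mathbb Z)$ vanishes. So $M\cong N$.
* If $d\equiv1\pmod4$, Theorem C gives $M\cong N$.
* If $d\equiv3\pmod4$, the surgery obstruction is cancelled by boundary connected sum with suitably oriented copies of Milnor's $E_8$-plumbing. Surgery and the $h$-cobordism theorem give $M\cong N\#\Sigma$ with $\Sigma\in bP_{d+1}$.

If the equivalence is oriented, then $W$ is an oriented bordism, and these diffeomorphisms preserve orientation. ∎
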